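# Entropy of braids in the categorified adjoint representation

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The category that Huerfano and Khovanov [HK] attach to the adjoint representation of a simply-laced quantum group comes with a braid group action. In weight zero this is an action on complexes of modules over the zigzag algebra $A(\Gamma)$. On the Grothendieck group a braid acts by a matrix, so its powers grow at an algebraic rate. Terms of a complex cancel in the Grothendieck group, however, and this matrix does not determine how fast the complexes themselves grow. In this paper we show that for every Dynkin diagram this growth is also governed by finitely many matrices.

Let $P=\oplus_a P_a$ be the sum of the indecomposable projective modules. We say that a copy of $P_a\{i\}$ in cohomological degree $j$ has *level* $i+j$. For a complex of projectives $X$, let $\|X\|_t$ be the sum of $e^{t\cdot\mathrm{level}}$ over the indecomposable terms of its minimal model. The *entropy* of a braid $\sigma$ is
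$$h_t(\sigma)=\lim_{k\to\infty}\tfrac1k\log\|\sigma^kP\|_t,\qquad t\in\mathbb R .$$
Collapsing the two gradings to the level gives the 2-Calabi–Yau category of $\Gamma$. Up to the sign of $t$, the function $h_t$ is then the categorical entropy of Dimitrov, Haiden, Katzarkov and Kontsevich [DHKK], who asked when $e^{h_t}$ is an algebraic function of $e^t$.

A *weak Perron unit* is a positive real algebraic unit that is at least as large as the modulus of each of its conjugates. We write $a_k\asymp b_k$ if $a_k/b_k$ stays between two positive constants for $k\geq1$.

**Theorem 1.** *Let $\Gamma$ be a simply-laced Dynkin diagram with $N$ positive roots, and let $\sigma\in\mathrm{Br}(\Gamma)$.*

*(i) There is a monic polynomial $\Pi(z,q)\in\mathbb Z[q,q^{-1}][z]$ such that $\Pi(e^{h_t(\sigma)},e^t)=0$ for all real $t$.*

*(ii) Either $\|\sigma^kP\|_0$ is bounded by a polynomial in $k$, or $\|\sigma^kP\|_0\asymp k^m\lambda^k$ for some integer $m\ge0$ and some $\lambda>1$.*

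*(iii) In the second case $\lambda$ is a weak Perron unit of degree at most $N$. It is the largest eigenvalue of an explicit piecewise linear homeomorphism of $\mathbb R_{\ge0}^N$.*

In type $A$ the complexes $\sigma P_a$ are described by curves in a punctured disc [KS], and the algebraicity of $\lambda$ is Thurston's theorem on stretch factors [Th]. In rank two the function $h_t$ was computed with automata by Bapat, Deopurkar and Licata [BDL] and by Heng [He]. To our knowledge no such result was available in type $E$. Our proof uses no surface.

The same method applies to cluster algebras. A *mutation loop* at a skew-symmetrizable $n\times n$ matrix $B$ is a sequence of mutations, followed by a relabelling, that returns to $B$. Iterating it gives seeds $t_k$, $k\in\mathbb Z$. Let $D(k)$ be one plus the largest degree of an $F$-polynomial of a cluster variable of $t_k$ with respect to $t_0$.

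**Theorem 2.** *For every mutation loop, either $D(k)$ is bounded by a polynomial, or $D(k)\asymp k^m\lambda^k$, where $\lambda>1$ is a weak Perron unit of degree at most $n$. The same holds for the degrees of the cluster variables of $t_k$ as Laurent polynomials with principal coefficients. If $\det B\ne0$, it also holds with trivial coefficients.*

Bellon and Viallet [BV] conjectured that the degrees of the iterates of a rational map grow at a rate that is an algebraic integer. This fails even for birational maps [BDJK]. Theorem 2 proves it for all cluster maps with nondegenerate exchange matrix. Fordy and Hone [FH] studied the entropy of cluster recurrences, and Ishibashi and Kano [IK] treated loops satisfying a hypothesis called sign stability. We assume no such hypothesis.

Both proofs have three steps.

(a) The iteration is described by an integral piecewise linear map.

(b) If two points of an orbit lie on opposite sides of a wall of this map, the product of their distances to the wall is bounded by an invariant pairing. This pairing depends only on the time between the two points.

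(c) Hence the orbit is linear up to a bounded error on every time interval of fixed length. One polynomial then annihilates the whole orbit up to a bounded error.

Step (b) is modelled on the intersection number of curves. Sections 2 and 3 carry out (a) and (b) for zigzag algebras, and Section 4 contains (c). The theorems are proved in Sections 5 and 6. We end with an example, a consequence, and the limits of the method.

## 2 Complexes over the zigzag algebra

### 2.1 Minimal complexes

We assume that $\Gamma$ has at least two vertices, the remaining case being trivial. Write $a\sim b$ for adjacent vertices. The graded algebra $A=A(\Gamma)$ has a basis of idempotents $(a)$, arrows $(a|b)$ and loops $(a|b|a)$. The loop at $a$ does not depend on $b$, and all other paths of length at least two vanish. The form that takes loops to $1$ and shorter paths to $0$ is a nondegenerate symmetric trace [HK].

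Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated graded projective $A$-modules. Each object has a minimal model
$$X=\bigoplus_aP_a\otimes M_a ,$$
unique up to isomorphism. Here the $M_a$ are bigraded vector spaces, and the differential involves only paths of lengths one and two. Its part of length one consists of maps $m_{ba}:M_a\to M_b$ for $a\sim b$. They preserve the level and satisfy
$$\sum_{b\sim a}m_{ab}m_{ba}=0. \tag{1}$$
Thus $M(X)=(M_a,m_{ba})$ is a bigraded module over the preprojective algebra. Below, a *module* is such a bigraded collection.

For a bigraded space $V$, let $[V]\in\mathbb N[q,q^{-1}]$ be its dimension graded by level. For $p\in\mathbb N[q,q^{-1}]$ put $|p|=p(1)$. Let $\alpha_a$ be the simple roots and $s_a$ the simple reflections. Set
$$x(X)=\sum_a[M_a]\,\alpha_a,\qquad \varepsilon_a(X)=\Big[M_a\Big/\sum_{b\sim a}\operatorname{im}m_{ab}\Big].$$

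### 2.2 The braid group action

The generator $\sigma_a$ acts by tensoring with the complex $P_a\otimes{}_aP\to A$, with $A$ in degree zero. These functors are equivalences and satisfy the braid relations [HK]. The complex $\sigma X$ is an iterated cone of shifts of the $\sigma P_a$. Therefore
$$\|\sigma X\|_t\le\|\sigma P\|_t\,\|X\|_t, \tag{2}$$
and the limit defining $h_t$ exists.

**Lemma 1.** *Let $V_a=\oplus_{b\sim a}M_b$ and $\mathrm{in}_a=(m_{ab}):V_a\to M_a$. Then*
$$x(\sigma_aX)=s_ax(X)+(1+q)\,\varepsilon_a(X)\,\alpha_a. \tag{3}$$
*The module $M(\sigma_aX)$ agrees with $M(X)$ away from $a$. For $b\sim a$, the image of its map from $a$ to $b$ is the projection of $\ker\mathrm{in}_a$ to $M_b$.*

*Proof.* The complex $\sigma_aX$ is the cone of $P_a\otimes(a)X\to X$. Sorting paths by length gives $(a)X=M_a\oplus V_a\oplus M_a$.

The first summand cancels against $P_a\otimes M_a\subset X$. This Gaussian elimination changes only components that have target $P_a$ and positive length.

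The only remaining component of length zero is $\pm\mathrm{in}_a$, from the second summand to the third. Cancelling its image leaves $\ker\mathrm{in}_a\oplus\operatorname{coker}\mathrm{in}_a$ at the vertex $a$, with the level of the cokernel raised by one. This elimination changes the differential only in length two. Counting terms gives (3). The component of length one from $a$ to $b$ is the projection on the kernel and zero on the cokernel. $\square$

Let $\Delta$ be the positive lift of the longest element $w_0$ of the Weyl group. Define $a^*$ by $w_0\alpha_a=-\alpha_{a^*}$, so that $\Delta\sigma_a=\sigma_{a^*}\Delta$.

**Lemma 2.** *We have $x(\Delta X)=-q\,w_0x(X)$ and $\varepsilon_{a^*}(\Delta X)=q\,\varepsilon_a(X)$.*

*Proof.* We claim that if $w\alpha_a=\alpha_b$, the positive lift of $w$ takes $P_a$ to a shift of $P_b$ of level zero.

For $w\neq1$, choose a right descent $c$ of $w$. Write $w=w'w''$, where $w''\in\langle s_a,s_c\rangle$ and $w'$ is minimal in its coset. The root $w''\alpha_a$ is positive. It is simple, because $w'$ takes $\alpha_a$ and $\alpha_c$ to positive roots and $w\alpha_a$ is simple. So either $c\not\sim a$ and $w''=s_c$, or $c\sim a$ and $w''=s_as_c$. In both cases (3) proves the claim for $w''$. Induction on length finishes the claim.

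Apply it to $w=w_0s_a$. Since $\sigma_aP_a$ is a shift of $P_a$ of level one, $\Delta P_a$ is a shift of $P_{a^*}$ of level one. Taking iterated cones gives $x(\Delta X)\le-qw_0x(X)$ coefficientwise. The same argument for $\Delta^{-1}$ gives equality. The second formula now follows from (3) and $\Delta\sigma_a=\sigma_{a^*}\Delta$. $\square$

### 2.3 Two adjacent vertices

Fix $a\sim b$. Let $Q$ be the largest quotient of $M(X)$ supported on $\{a,b\}$. Its maps $u:Q_b\to Q_a$ and $v:Q_a\to Q_b$ satisfy $uv=0$ and $vu=0$. Put
$$p_{ab}(X)=[\ker v/\operatorname{im}u],\qquad p_{ba}(X)=[\ker u/\operatorname{im}v].$$
These are the graded multiplicities of the simple modules $S_a$ and $S_b$ as direct summands of $Q$.

**Lemma 3.** *We have $\varepsilon_a(X)=[\operatorname{coker}u]$ and $\varepsilon_b(\sigma_aX)=[\operatorname{im}u]$.*

*Proof.* Let $I_a=\sum_{c\ne b}\operatorname{im}m_{ac}$ and $I_b=\sum_{c\ne a}\operatorname{im}m_{bc}$. By (1),
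$$Q_a=M_a/(I_a+m_{ab}I_b).$$
This gives the first formula. By Lemma 1, $\varepsilon_b(\sigma_aX)$ is the graded dimension of $M_b/(I_b+m_{ab}^{-1}I_a)$. The map $m_{ab}$ identifies this space with $\operatorname{im}u$. $\square$

Put $\hom(X,Y)=\sum_{i,j}\dim\operatorname{Hom}_{\mathcal K}(X,Y\{i\}[j])$. This number is finite and invariant under the braid group. The next proof is a form of Mukai's lemma; compare [IU].

**Proposition 1.** *For all $X,Y\in\mathcal K$,*
$$|p_{ab}(X)|\cdot|p_{ba}(Y)|\le\hom(X,Y).$$
*If $\hom(X,X)=2$, then $p_{ab}(X)=0$ or $p_{ba}(X)=0$.*

*Proof.* Let $M=M(X)$ and $M'=M(Y)$. Sorting by path length splits the Hom complex from $X$ to $Y$ as $C^0\oplus C^1\oplus C^2$. Its differential is the sum of a differential $\delta:C^0\to C^1\to C^2$, which depends only on $M$ and $M'$, and a map $C^0\to C^2$.

Write $H^i(M,M')$ for the cohomology of $\delta$. These groups are defined for all modules and have long exact sequences in each variable. The trace of $A$, combined with the supertrace on multiplicity spaces, gives a functional $\mathrm{Tr}$ that vanishes on supercommutators. The pairing $\mathrm{Tr}(f'f)$ is perfect, so
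$$H^2(M,M')\cong H^0(M',M)^*.$$

A $\delta$-cocycle in $C^1$ is a cocycle of the Hom complex. If it is a coboundary there, it lies in $\delta C^0$. Hence
$$\dim H^1(M,M')\le\hom(X,Y).$$
Now let $X=Y$. The identity and any element of $C^2$ with nonzero trace give two further classes. They are independent modulo the classes from $C^1$, because coboundaries have no component in $C^0$ and have trace zero. So $\hom(X,X)=2$ forces $H^1(M,M)=0$.

It remains to show that $\dim H^1(M,M')\ge|p_{ab}(X)||p_{ba}(Y)|$. Let $Q=M/K$ and $Q'=M'/K'$ be the largest quotients supported on $\{a,b\}$. The modules $K$ and $K'$ are generated at other vertices. Therefore
$$H^0(K,Q')=0,\qquad H^2(Q,K')\cong H^0(K',Q)^*=0.$$
It follows that in
$$H^1(Q,M')\to H^1(Q,Q')\to H^1(M,Q')$$
the first map is surjective and the second is injective. The composite factors through $H^1(M,M')$. So $\dim H^1(M,M')\ge\dim H^1(Q,Q')$. Finally, $H^1$ is additive and $H^1(S_a,S_b)=\mathbb C$. $\square$

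## 3 Coordinates

### 3.1 Lusztig data of a complex

Let $\mathbf i=(i_1,\dots,i_N)$ be a reduced word for $w_0$, and put $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$. Define $\nu^{\mathbf i}(X)\in\mathbb N[q,q^{-1}]^N$ by
$$\nu_l=\varepsilon_{i_l}(\sigma_{i_{l-1}}\cdots\sigma_{i_1}X).$$
These coordinates are a version for complexes of Lusztig's parametrization [Lu]. Baumann and Kamnitzer [BK] obtained that parametrization from preprojective modules, and Park [Pa] studied a related braid action on extended crystals. We prove the properties we need directly.

**Proposition 2.**

*(a) $x(X)=\sum_l\nu_l\beta_l$.*

*(b) (Rotation.) For the reduced word $(i_2,\dots,i_N,i_1^*)$, the data of $\sigma_{i_1}X$ are $(\nu_2,\dots,\nu_N,q\nu_1)$.*

*(c) (Braid moves.) Interchanging two consecutive commuting letters interchanges their entries. Suppose that $(a,b,a)$ is replaced by $(b,a,b)$, and let $h$ be the braid given by the preceding letters. Only the three corresponding entries $(\nu_1,\nu_2,\nu_3)$ change. Their new values satisfy*
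$$\nu_2'=\nu_1-p_{ab}(hX)=\nu_3-p_{ba}(hX),\qquad \nu_1'+\nu_2'=\nu_2+\nu_3,\qquad \nu_2'+\nu_3'=\nu_1+\nu_2. \tag{4}$$

*Proof.* Iterating (3) gives
$$x(\sigma_{i_l}\cdots\sigma_{i_1}X)=s_{i_l}\cdots s_{i_1}\Big(x(X)-(1+q)\sum_{j\le l}\nu_j\beta_j\Big). \tag{5}$$
Take $l=N$ and use Lemma 2 to obtain (a). Lemma 2 also gives (b).

In (c), the entries outside the move are unchanged by the braid relations. Apply (5) to $hX$ and to both sides of the relation. For commuting letters this shows that the entries are interchanged. For $a\sim b$ it gives the last two equations of (4).

By Lemma 3 for $hX$,
$$\nu_1=[\operatorname{coker}u],\quad \nu_2=[\operatorname{im}u],\quad \nu_1'=[\operatorname{coker}v],\quad \nu_2'=[\operatorname{im}v].$$
So $\nu_3=\nu_1'+\nu_2'-\nu_2=[\ker u]$. Hence $\nu_1-\nu_2'=p_{ab}(hX)$ and $\nu_3-\nu_2'=p_{ba}(hX)$. $\square$

Write $[y]_+=\max(y,0)$. Suppose that $\hom(X,X)=2$ and set $q=1$. By Proposition 1,
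$$|p_{ab}(hX)|=[\nu_1-\nu_3]_+,\qquad |p_{ba}(hX)|=[\nu_3-\nu_1]_+ .$$
Thus (4) becomes Lusztig's rule $\nu_2'=\min(\nu_1,\nu_3)$.

Fix $\mathbf i$ and a positive braid $\sigma$. Every letter begins some reduced word for $w_0$, and any two such words are related by braid moves. So a fixed finite sequence of braid moves and rotations takes $\nu^{\mathbf i}(X)$ to $\nu^{\mathbf i}(\sigma X)$.

Perform this sequence on real vectors, with $q=1$ and Lusztig's rule. We obtain a piecewise linear homeomorphism $\phi$ of $\mathbb R^N$, which restricts to a homeomorphism of $\mathbb R^N_{\ge0}$. Put $\ell(\nu)=\sum_l\nu_l\operatorname{ht}(\beta_l)$. Whenever $\hom(X,X)=2$, we have at $q=1$
$$\nu^{\mathbf i}(\sigma^kX)=\phi^k\nu^{\mathbf i}(X),\qquad \|\sigma^kX\|_0=\ell(\phi^k\nu^{\mathbf i}(X)). \tag{6}$$

### 3.2 Convexity

**Lemma 4.** *The function $\ell\circ\phi^k$ is convex. There is a constant $C$, independent of $k$, such that*
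$$0\le\ell(\phi^k\nu)\le C\|\sigma^kP\|_0\,|\nu|\qquad\text{for }\nu\in\mathbb R^N_{\ge0}.$$

*Proof.* Take any word $(j_1,j_2,\dots)$, real numbers $\nu_l$, and a vector $x^0$ in the span of the roots. Put
$$x^l=s_{j_l}x^{l-1}+2\nu_l\alpha_{j_l}.$$
Step $l$ changes only the coordinate $x^l_{j_l}$. These numbers, together with the coordinates of $x^0$, are linear coordinates for $(x^0,\nu)$.

Apply Lusztig's rule to a subword $(a,b,a)$ in positions $l+1,l+2,l+3$. The vectors $x^l$ and $x^{l+3}$ do not change. Substitution shows that the single coordinate $z=x_a^{l+1}$ is replaced by $z'$, where
$$z+z'=\max\big(x^l_a+x^{l+3}_b,\ x^l_b+x^{l+3}_a\big).$$
This is the tropical form of the exchange relation at $z$ in the cluster seed of the word. Mutation at $z$ gives the seed of the new word; this holds for arbitrary, not necessarily reduced, words [SW]. Cluster variables are Laurent polynomials with nonnegative coefficients [FZ1, GHKK]. So after finitely many braid moves, every coordinate is a maximum of linear functions of the initial coordinates.

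Given $\nu\in\mathbb R^N$, apply this to the infinite word $\mathbf i\,\mathbf i^*\,\mathbf i\cdots$. Repeat the entries of $\nu$ periodically and take $x^0=\sum\nu_l\beta_l$.

Braid moves preserve $\sum\nu_l\beta_l$, and a rotation replaces it by $x^1$. Thus a rotation amounts to reading one letter of the infinite word, and a braid move is performed in every period of the unread part. The vector reached after the moves defining $\phi^k$ is $\sum(\phi^k\nu)_l\beta_l$. It depends on finitely many braid moves, so its coordinates are convex functions of $\nu$. Their sum is $\ell(\phi^k\nu)$.

Let $E_l=(\sigma_{i_{l-1}}\cdots\sigma_{i_1})^{-1}P_{i_l}$. After $l-1$ rotations this object becomes $P_{i_l}$, whose data are $(1,0,\dots,0)$ by Proposition 2(a). So $\nu^{\mathbf i}(E_l)$ is the $l$-th basis vector at $q=1$. By (6) and (2), the required bound holds on basis vectors. Convexity and homogeneity extend it to the orthant. $\square$

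## 4 Recurrences with bounded error

### 4.1 The basic lemma

Let $R=\mathbb Z[q,q^{-1}]$. Consider vectors $\xi_k\in R^N$ and polynomials $p_k^{r,\pm}\in\mathbb N[q,q^{-1}]$, for $k\ge0$ and $1\le r\le L$. We make two assumptions.

First, for every $\epsilon\in\{+,-\}^L$ there are $T_\epsilon\in GL_N(R)$ and $v_{r,\epsilon}\in R^N$ such that, for all $k$,
$$\xi_{k+1}=T_\epsilon\xi_k+\sum_rp_k^{r,-\epsilon_r}\,v_{r,\epsilon}. \tag{7}$$
Second, there are constants $C_j$, $j\in\mathbb Z$, such that
$$|p_k^{r,+}|\cdot|p_l^{r,-}|\le C_{l-k}\qquad\text{for all }r,k,l. \tag{8}$$
Let $\chi(z)=\prod_\epsilon\det(z-T_\epsilon)=\sum_{j=0}^d\chi_jz^j$.

**Lemma 5.** *There is a constant $C$ with the following property. For every $k$, the vector*
$$\rho_k=\sum_{j=0}^d\chi_j\,\xi_{k+j}$$
*is a sum of at most $dL$ terms $p\,w$. In each term, $p$ is one of the $p_l^{r,\pm}$ with $k\le l<k+d$, it satisfies $|p|\le C$, and $w$ belongs to a finite set independent of $k$.*

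*Proof.* Let $C=\max_{|j|<d}C_j$. We choose $\epsilon$ depending on $k$.

If $p_l^{r,+}=0$ for all $k\le l<k+d$, take $\epsilon_r=-$. Otherwise take $\epsilon_r=+$. In that case $|p_l^{r,+}|\ge1$ for some $l$ in this interval. So (8) gives $|p_{l'}^{r,-}|\le C$ for every $l'$ in the interval.

In both cases $|p_l^{r,-\epsilon_r}|\le C$ throughout the interval. Use (7), with this $\epsilon$, to express each $\xi_{k+j}$ through $\xi_k$. The coefficient of $\xi_k$ in $\rho_k$ is $\chi(T_\epsilon)$, which vanishes by the Cayley–Hamilton theorem. The other terms have the stated form. $\square$

### 4.2 Piecewise linear maps

A *fold* of $\mathbb R^N$ is a map $\xi\mapsto T\xi+[y(\xi)]_+v$, where $y$ is an integral linear form, $v\in\mathbb Z^N$, and both linear pieces lie in $GL_N(\mathbb Z)$. We allow $y=0$.

Let $\phi$ be a composition of $L$ folds. Let $Y^r(\xi)$ be the value of the $r$-th form on the image of $\xi$ under the preceding folds. For a sign vector $\epsilon$, the conditions $\epsilon_rY^r\ge0$ define a closed convex cone. On it, $\phi$ agrees with the product $T_\epsilon$ of the corresponding linear pieces.

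For an orbit $\xi_k=\phi^k\xi_0$ in $\mathbb Z^N$, equation (7) holds with $p_k^{r,\pm}=[\pm Y^r(\xi_k)]_+$. We call the orbit *coherent* if (8) holds as well.

**Proposition 3.** *Let $\xi_k$ be a coherent orbit. Suppose that $|\xi_k|\le C(1+\ell(\xi_k))$ for an integral linear form $\ell$.*

*(a) Either $|\xi_k|$ is bounded by a polynomial, or $|\xi_k|\asymp k^m\lambda^k$ with $\lambda>1$.*

*(b) In the second case there are $v$ and $\epsilon$ with $\ell(v)>0$ and $\phi v=T_\epsilon v=\lambda v$. The vector $v$ lies in every closed convex cone containing the orbit.*

*(c) Suppose also that the orbit lies in a rational polyhedral cone $\Omega$ on which every $\ell\circ\phi^k$ is convex. Suppose that $|\ell(\phi^k\xi)|\le D_k|\xi|$ on $\Omega$, where $\limsup D_k^{1/k}\le\lambda$. Then $\lambda$ is a weak Perron unit.*

*Proof.* (a) By Lemma 5, the series $z^d\chi(1/z)\sum\xi_kz^k$ has bounded coefficients. So $\sum\xi_kz^k$ is meromorphic in the unit disc, with finitely many poles.

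Subtract the principal parts. The remainder is holomorphic in the disc and is $O((1-|z|)^{-d-1})$. By Cauchy's estimate its coefficients are $O(k^{d+1})$. If there are no poles, we are done. Otherwise
$$\xi_k=k^m\lambda^k(w_k+o(1)),\qquad w_k=\sum_{j=1}^Gv_j\zeta_j^k ,$$
where $\lambda>1$, the $v_j$ are nonzero, and the $\zeta_j$ are distinct numbers of modulus one.

By the Vandermonde determinant, $\max_{0\le j<G}|w_{k+j}|$ is bounded below independently of $k$. Since $|\xi_{k+1}|\le C'|\xi_k|$, we get $|\xi_k|\asymp k^m\lambda^k$.

(b) Choose $k_i\to\infty$ with $\zeta_j^{k_i}\to1$ for all $j$. Then
$$w_k=\lim_i\ \xi_{k+k_i}/(k_i^m\lambda^{k+k_i}).$$
Hence $\phi w_k=\lambda w_{k+1}$ and $|w_k|\le C\ell(w_k)$.

Suppose that $Y^r(w_k)>0>Y^r(w_l)$. Then the left side of (8) at the times $k+k_i$ and $l+k_i$ tends to infinity, while the right side is constant. This is impossible. So all the $w_k$ lie in one cone $\{\epsilon_rY^r\ge0\}$.

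Their mean $v=\lim_K\frac1K\sum_{k<K}w_k$ lies in the same cone. It satisfies $T_\epsilon v=\lambda v$ and $\ell(v)>0$.

(c) Put $T=T_\epsilon$. Since $T\in GL_N(\mathbb Z)$, the number $\lambda$ is an algebraic unit. Let $\pi$ be its minimal polynomial, and let $U$ be the smallest rational subspace containing $v$. By minimality, $TU=U$ and $\pi(T)U=0$.

Compose the form of each fold with the preceding linear pieces. The result is rational, so it either is nonzero at $v$ or vanishes on $U$. Therefore $\phi=T$ near $v$ in $U$. By homogeneity, $\phi^k=T^k$ near $v$ in $U$ for each $k$.

Choose an integral $w\in U$ with $\ell(w)\ne0$. The space $U$ lies in the span of the smallest face of $\Omega$ containing $v$. So $v\pm\theta_0w\in\Omega$ for some $\theta_0>0$. On $[-\theta_0,\theta_0]$, the convex function $\theta\mapsto\ell(\phi^k(v+\theta w))$ is $O(D_k)$, and its derivative at zero is $\ell(T^kw)$. Hence
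$$\ell(T^kw)=O(D_k).$$
This is a nonzero rational sequence annihilated by $\pi$. It equals $\sum_\mu c_\mu\mu^k$, summed over the conjugates $\mu$ of $\lambda$. The $c_\mu$ are conjugate to one another, so none vanishes. Thus $|\mu|\le\lambda$ for every $\mu$. $\square$

## 5 Entropy of a braid

We now prove Theorem 1. By Lemma 2, multiplying $\sigma$ by the central element $\Delta^2$ multiplies $\|\sigma^kP\|_t$ by $e^{2kt}$. So we may assume that $\sigma$ is positive.

Take the sequence of moves for $\sigma$ from Section 3.1. Suppose that it has $L$ moves of the form $(a,b,a)\to(b,a,b)$. For the $r$-th of these, let $h_r$ be the braid that occurs in (4), composed with the letters already rotated. For $X\in\mathcal K$ put
$$\xi_k=\nu^{\mathbf i}(\sigma^kX),\qquad p_k^{r,+}=p_{ab}(h_r\sigma^kX),\qquad p_k^{r,-}=p_{ba}(h_r\sigma^kX).$$
Each of the two expressions for $\nu_2'$ in (4) writes the move as an invertible integral linear map plus an error term. This gives (7). Proposition 1 gives (8), since
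$$|p_k^{r,+}|\,|p_l^{r,-}|\le\hom(h_r\sigma^kX,h_r\sigma^lX)=\hom(X,\sigma^{l-k}X).$$

### 5.1 The growth rate

Take $X=P_a$ and $q=1$. Lusztig's rule is the fold
$$(\nu_1,\nu_2,\nu_3)\mapsto(\nu_2+\nu_3-\nu_1,\ \nu_1,\ \nu_2)+[\nu_1-\nu_3]_+\,(1,-1,1).$$
By (6), the sequence $\xi_k$ is a coherent orbit of $\phi$, and $\ell(\xi_k)=\|\sigma^kP_a\|_0$. Apply Proposition 3(a) and sum over $a$. This proves (ii).

In the exponential case, choose $a$ with the largest growth rate $\lambda$. Lemma 4 verifies the hypothesis of Proposition 3(c), with $\Omega=\mathbb R^N_{\ge0}$. So $\lambda$ is a weak Perron unit. It is an eigenvalue of an integral $N\times N$ matrix, so its degree is at most $N$.

By Proposition 3(b), $\lambda$ is an eigenvalue of $\phi$ on the orthant. If $\phi v=\mu v$ with $v\ge0$ and $v\neq0$, Lemma 4 gives $\mu^k=O(\|\sigma^kP\|_0)$. So $\mu\le\lambda$. This proves (iii). $\square$

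### 5.2 The entropy function

Let $\inf\sigma$ be the largest $j$ for which $\Delta^{-j}\sigma$ is positive, and put $\sup\sigma=-\inf\sigma^{-1}$. We use two published results.

- The smallest and largest levels in the minimal model of $\sigma P$ are $\inf\sigma$ and $\sup\sigma$ (Brav and Thomas [BT]; Licata and Queffelec [LQ]).
- The limits $\tau_-=\lim\inf(\sigma^k)/k$ and $\tau_+=\lim\sup(\sigma^k)/k$ exist and are rational (Lee and Lee [LL]).

Take $X=P$ and fix $t$. Let $\tau=\tau_+$ if $t\ge0$ and $\tau=\tau_-$ if $t<0$. The first result gives $h_t\ge t\tau$.

In Lemma 5, each polynomial $p$ has at most $C$ monomials. It is computed from an object obtained from $\sigma^kP$ by one of finitely many braids. So its exponents lie within a bounded distance of the interval $[\inf\sigma^k,\sup\sigma^k]$. Therefore
$$|\rho_k(e^t)|\le e^{kt\tau+o(k)}.$$

Let $Z(z)=\sum_k\|\sigma^kP\|_t\,z^k$. By Proposition 2(a), its coefficients are $\ell(\xi_k(e^t))$. So $z^d\chi(1/z,e^t)Z(z)$ is holomorphic for $|z|<e^{-t\tau}$.

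The series $Z$ has positive coefficients. By Pringsheim's theorem it is singular at $z=e^{-h_t}$. If $h_t>t\tau$, this forces $\chi(e^{h_t},e^t)=0$.

Choose $J>0$ with $J\tau_\pm\in\mathbb Z$. Then (i) holds with
$$\Pi(z,q)=\chi(z,q)\,(z^J-q^{J\tau_+})\,(z^J-q^{J\tau_-}).\qquad\square$$

## 6 Cluster algebras

### 6.1 An invariant pairing

Let $S=\operatorname{diag}(s_1,\dots,s_n)$ be the minimal positive integral matrix for which $SB$ is skew-symmetric. It is preserved by the loop. In this section $t$ denotes a seed, with exchange matrix $B_t=(b_{ij})$.

With respect to $t$, a cluster variable $u$ has a $g$-vector $g_u$ and an $F$-polynomial $F_u$. We use the following facts. The first two are results and conjectures of [FZ4], established in general through [GHKK]; see also [DWZ, Ca]. The third is from [CL].

1. $F_u$ has nonnegative coefficients and constant term $1$. It has a monomial $y^{f_u}$ divisible by all its other monomials. Replacing $B$ by $-B$ replaces $F_u$ by $y^{f_u}F_u(y^{-1})$, and replaces $g_u$ by $\check g_u=g_u+B_tf_u$.

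2. Let primes refer to the seed $\mu_jt$, and omit $u$. Then $g_j'=-g_j$, and $g_i'=g_i+[b_{ij}]_+g_j+b_{ij}[-g_j]_+$ for $i\ne j$. If $y'$ is the $Y$-seed mutation of $y$, then
$$(1+y_j')^{[g_j]_+}F(y)=(1+y_j)^{[-g_j]_+}F'(y').$$

3. The denominator vector of a cluster variable not in $t$ is nonnegative.

For $r\in\mathbb R^n$, let $F[r]$ be the maximum of $\langle c,r\rangle$ over the exponents $c$ of $F$. Thus $F[r]\ge0$. The tropical form of the identity in fact 2 is
$$F[r]-[-g_j]_+[r_j]_+=F'[r']-[g_j]_+[-r_j]_+ , \tag{9}$$
where $r_j'=-r_j$ and $r_i'=r_i+[b_{ji}]_+r_j-b_{ji}[r_j]_+$ for $i\ne j$. In particular,
$$F[r]\ge[-g_j]_+[r_j]_+ .$$

The vector $Sg_u$ mutates by the same rule as $r$. Apply (9) to the pairs $(u,Sg_{u'})$ and $(u',Sg_u)$, and add. We find that
$$(u\|u')=F_u[Sg_{u'}]+F_{u'}[Sg_u]$$
does not depend on the seed. This is Cao's $F$-invariant [Ca], a version of the $E$-invariant of [DWZ]. In every seed,
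$$[(g_u)_j]_+\,[-(g_{u'})_j]_+\le(u\|u'). \tag{10}$$
Applying this to $-B$ gives the same inequality for the vectors $\check g$, with the pairing of $-B$.

For the $j$-th variable $x_j$ of $t$ we have $(x_j\|u)=s_j(f_u)_j$. By the symmetry of the pairing, $D(k)$ is comparable to one plus the size of the $f$-vectors of the variables of $t_0$ with respect to $t_k$.

Taking $r=e_j$ above gives $g_j\ge-f_j$. The exponents in the Laurent expansion of $u$ are $g+B_tc$, where $c$ runs over the exponents of $F$. So fact 3 bounds $g_j$ from above. In the seeds $t_k$, whose matrix is $B$, we obtain
$$|g|\le C(1+|f|). \tag{11}$$

### 6.2 Proof of Theorem 2

We first derive the mutation rule for $f$, which is due to Fujiwara and Gyoda [FG]. Taking $r=e_i$ in (9) gives $f_i'=f_i$ for $i\ne j$.

Next take $r_j=-1$ and $r_i=[b_{ji}]_+$ for $i\neq j$, so that $r'=e_j$. Then $f_j'=F[r]+[g_j]_+$. Let $\check F$ be the $F$-polynomial for $-B$. By fact 1, $F[r]=\langle f,r\rangle+\check F[-r]$. The mutation for $-B$ takes $-r$ to $-e_j$, so (9) gives $\check F[-r]=[-\check g_j]_+$. Hence
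$$f_j'=-f_j+\sum_i[b_{ji}]_+f_i+[g_j]_++[-\check g_j]_+ . \tag{12}$$

Neither $g_j$ nor $\check g_j$ involves $f_j$. So a mutation acts on $(g,f)\in\mathbb R^{2n}$ by a composition of folds whose forms are $\pm g_j$ and $\pm\check g_j$. Let $\phi$ be the composite along the loop.

Fix a variable $u$ of $t_0$. Its vectors $\xi_k=(g_u,f_u)$ with respect to $t_k$ form an orbit of $\phi$. Let $u_k$ be the translate of $u$ by the $k$-th power of the loop. At a given step of the loop, the form of a fold at time $k$ is, up to sign, a coordinate of $g$ or $\check g$ of $u_{-k}$ in a fixed seed. The pairing $(u_{-k}\|u_{-l})$ depends only on $l-k$. So the orbit is coherent by (10).

Put $\ell(g,f)=\sum s_if_i$. By (11), Proposition 3(a) applies. Taking the maximum over $u$ gives the alternative for $D(k)$.

It remains to verify the hypothesis of Proposition 3(c) for an orbit of largest growth rate. Take any integral $(g,f)$. Consider the cluster algebra with coefficients $y_j=z^{-s_jg_j}$ in the tropical semifield generated by $z$. Give $z$ degree one and $x_j$ degree $s_jf_j$.

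The mutation of the coefficients is the rule for $g$ in fact 2. Taking top degrees in the exchange relation gives (12), multiplied by $s_j$. The separation formula [FZ4, Corollary 6.3] therefore gives
$$\ell(\phi^k(g,f))=\sum_{u'\in t_k}\Big(\langle g_{u'},Sf\rangle+F_{u'}[Sg]+F_{u'}[-S(g+Bf)]\Big),$$
where $g_{u'}$ and $F_{u'}$ are taken with respect to $t_0$. By homogeneity and continuity this holds on all of $\mathbb R^{2n}$.

The right side is convex. By (11), its absolute value is at most $C\,D(k)\,|(g,f)|$. So $\lambda$ is a weak Perron unit. Each $T_\epsilon$ is block triangular with two integral $n\times n$ diagonal blocks, so $\lambda$ has degree at most $n$.

Finally, with principal coefficients the exponents of a cluster variable are $(g+Bc,c)$ with $0\le c\le f$. Both $c=0$ and $c=f$ occur. By (11), the degrees of the variables of $t_k$ are comparable to $D(k)$. If $\det B\ne0$, then $f=B^{-1}(\check g-g)$, and the same holds with trivial coefficients. $\square$

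## 7 Examples and remarks

**1.** Let $\Gamma=A_2$, $\mathbf i=(1,2,1)$ and $\sigma=\sigma_1^2\sigma_2^3$. The objects $\sigma^kP_a$, $k\geq1$, have data $(\nu_1,0,\nu_3)$ with $\nu_1-\nu_3\in\mathbb N[q,q^{-1}]$. By Proposition 2, $\sigma$ takes these data to
$$(\nu_1+(1+q)\gamma,\ 0,\ \nu_1+\gamma),\qquad\gamma=q\nu_1+q^2(\nu_1-\nu_3).$$
So $e^{h_t}$ is the larger root of
$$z^2-(1+q+q^2+q^3)z+q^3,\qquad q=e^t.$$
At $t=0$ this root is $2+\sqrt3$, the stretch factor of the pseudo-Anosov braid $\sigma$.

**2.** There are only finitely many weak Perron numbers of bounded degree below a given bound. So the entropies $h_0$ of the braids of a fixed Dynkin type form a closed discrete set. In particular, there is a least positive entropy in each type where one occurs.

The entropy $h_0$ can also be computed exactly. The map $\phi$ is linear on finitely many explicit cones, and $e^{h_0}$ is the maximum of $1$ and the eigenvalues that have an eigenvector in the nonnegative part of the corresponding cone. Likewise, the growth rates of all mutation loops of rank $n$ form a closed discrete set, although $B$ is allowed to vary.

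**3.** Lemma 5 gives a linear recurrence only up to a bounded error. We have not proved that the error eventually vanishes, that is, that $\sum_k\|\sigma^kP\|_0z^k$ is rational. Proposition 1 holds for every graph. The finite system of coordinates, however, comes from the longest element of the Weyl group, and we do not know whether Theorem 1 holds beyond Dynkin diagrams.
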